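\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\ab}{\mathrm{ab}}

\title[Homology stability over division algebras]{Homology stability for the
general linear group of a division algebra and Milnor's conjecture for the
quaternions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a noncommutative central division algebra over a local field. We
prove that $H_d(\GL_n(D),\GL_{n-1}(D);\Q)=0$ for $2d<3n-\sqrt n$. Thus Sah's
stability range $d<n$, which is sharp for local fields, is not sharp for any
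such $D$. For the real quaternions $\HH$ the same vanishing holds with
integral coefficients, and with coefficients in $\Z/\ell$ it holds for
$3d<5n$. We deduce Milnor's conjecture on the homology of Lie groups made
discrete for $\GL_n(\HH)$ and $\SL_n(\HH)$ in degrees $d\leq(5n+1)/3$.
\end{abstract}

\maketitle

\section{Introduction}

For a ring $D$, the relative groups $H_d(\GL_n(D),\GL_{n-1}(D))$ measure how
much the homology of the general linear group changes when the rank goes up by
one. When $D$ is a division ring they vanish for $n$ large compared with $d$,
by van der Kallen \cite{vdk}. One would like to know the largest
\emph{slope} $\mu$ for which they vanish in degrees $d<\mu n-o(n)$, since this
determines how much of the homology of $\GL_n(D)$ is governed by algebraic
$K$-theory.

For an infinite field $F$, Suslin \cite{sus:gl} proved vanishing for $d<n$ and
identified the group in degree $d=n$ with the Milnor $K$-group $K^M_n(F)$. If
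$F$ is a local field, all of these groups contain elements of infinite order,
so the slope is exactly $1$, even rationally. Sah \cite[Appendix B]{sah}
established the range $d<n$ for every division ring with infinite centre. To
our knowledge this range has not been improved for noncommutative division
algebras over local fields, and it has been an open question whether it is
sharp for them, even for the real quaternions $\HH$.

The case of $\HH$ bears on a conjecture of Milnor \cite{milnor}. This asserts
that for a Lie group $G$, with underlying discrete group $G^\delta$, the map
$BG^\delta\to BG$ is an isomorphism on homology with finite coefficients.
Suslin \cite{sus:loc} proved the stable version for the general linear groups
of $\R$, $\mathbb C$ and $\HH$, and Sah's stability theorem then gives the
conjecture for $\GL_n(\HH)$ in degrees $d\leq n$. More recently Galatius,
Kupers and Randal-Williams \cite[\S1.3]{gkrw} obtained larger slopes for
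certain commutative rings: $4/3$ rationally when $K_2\otimes\Q=0$, $3/2$ modulo
$\ell$ when the units are $\ell$-divisible, and $5/3$ modulo $\ell$ for
algebraically closed fields. In particular they proved Milnor's conjecture for
$\GL_n(\mathbb C)$ in degrees $d<5n/3-1$.

We prove the following.

\begin{thm}\label{thm:main}
Let $D$ be a central division algebra of degree $m\geq2$ over a local field,
and let $n\geq1$.
\begin{enumerate}
\item $H_d(\GL_n(D),\GL_{n-1}(D);\Q)=0$ for $2d<3n-\sqrt n$.
\item For every prime $\ell$, $H_d(\GL_n(\HH),\GL_{n-1}(\HH);\Z/\ell)=0$ for
$3d<5n$.
\item $H_d(\GL_n(\HH),\GL_{n-1}(\HH);\Z)=0$ for $2d<3n-\sqrt n$.
\item Milnor's conjecture holds for $\GL_n(\HH)$ and $\SL_n(\HH)$ in degrees
$d\leq(5n+1)/3$.
\item $H_{mn}(\GL_n(D),\GL_{n-1}(D);\Q)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Statements (1)--(4) are Corollary \ref{cor:local}, Theorem \ref{thm:quat},
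Corollary \ref{cor:integral} and Corollary \ref{cor:milnor} respectively.
Statement (5) is Lemma \ref{lem:upper}.
\end{proof}

The framework of the proof is that of \cite{gkrw}. The chains on all the groups
$\GL_n(D)$ form an $E_\infty$-algebra, whose double bar construction computes
homology with coefficients in the tensor square of the Steinberg module. The
main structural results of \cite{gkrw} concern commutative rings. In Sections
\ref{sec:st} and \ref{sec:P} we prove what we need of them for division rings,
using bar constructions in place of cell attachments.

This alone gives only slope $1$, and two further points are needed for
statement (1). The first is where noncommutativity enters. In a field, $a$
determines $1-a$; but in $D$ the reduced norms of $a$ and $1-a$ can be varied
independently. Over a local field this makes the Steinberg relations so
numerous that they kill every symbol up to torsion (Lemma \ref{lem:symbols}).
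This happens although the rational $K_2$ of the centre is very large. The
second point is that vanishing of products of degree one classes does not
imply vanishing of their Massey products. We control these using the homology
of free two-step nilpotent Lie algebras, and this is the source of the term
$\sqrt n$.

We do not determine the optimal slope. For $\HH$, statements (3) and (5) place
the integral slope between $3/2$ and $2$. Nor do we prove Milnor's conjecture
for $\SL_n(\HH)$ outside the range of statement (4).

\section{Notation and Background Results}

Throughout, $D$ is a division ring whose centre $F$ is infinite. We write
$G_n=\GL_n(D)$, with $G_0$ trivial. Vector spaces over $D$ are right vector
spaces of finite dimension. Linear groups are discrete unless we say otherwise,
and $k$ denotes a prime field of coefficients.

\subsection{Symbols}

Put
\[
K_2^M(D):=\frac{D^\times_{\ab}\otimes D^\times_{\ab}}
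{\langle a\otimes(1-a)\mid a\in D\setminus\{0,1\}\rangle}.
\]
When $D$ is noncommutative this should not be confused with Quillen's $K_2(D)$.
We will apply the following theorem to subfields and splitting fields of $D$.

\begin{thm}[Suslin, \cite{sus:gl}]\label{thm:suslin}
Let $E$ be an infinite field. With the product induced by block sum of
matrices, the graded ring
\[
\bigoplus_{r\geq0}\mathrm{Coker}\big(H_r(\GL_{r-1}(E);\Z)\to
H_r(\GL_r(E);\Z)\big)
\]
is isomorphic to $K^M_\bullet(E)$, by a map which is the identity of
$E^\times$ in degree one.
\end{thm}

\subsection{Homology of triangular groups}

Let $U$ be an $F$-vector space of any dimension, on which $F^\times$ acts by
scalars. Suslin showed that
\begin{equation}\label{eq:scalars}
H_p(F^\times;H_q(U;k))=0\qquad\text{for all }p\geq0,\ q>0
\end{equation}
(see \cite[\S1]{sus:gl} and \cite[\S1]{ns}).

\begin{lem}\label{lem:triangular}
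Let $I$ be a finite poset and let $V=\bigoplus_{a\in I}V_a$ be a $D$-vector
space. Let $\Gamma_I\subset\GL(V)$ be the group of automorphisms which map each
$V_b$ into $\bigoplus_{a\leq b}V_a$. Then the inclusion
$\prod_a\GL(V_a)\to\Gamma_I$ induces an isomorphism on $H_\bullet(-;k)$.
\end{lem}

\begin{proof}
We may discard the zero summands. Choose a minimal element $a\in I$. Then
\[
\Gamma_I=U\rtimes\big(\GL(V_a)\times\Gamma_{I\setminus\{a\}}\big),\qquad
U=\bigoplus_{b>a}\mathrm{Hom}_D(V_b,V_a).
\]
The subgroup $F^\times\subset\GL(V_a)$ is central in the quotient by $U$ and
acts on $U$ by scalars. By \eqref{eq:scalars} and the Hochschild--Serre
spectral sequence, the quotient has zero homology with coefficients in
$H_q(U;k)$ for $q>0$. So it has the same homology as $\Gamma_I$. Now use the
K\"unneth formula and induction on $|I|$.
\end{proof}

\subsection{Steinberg modules}\label{sec:steinberg}

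Let $V$ have dimension $n$. Let $S(V)$ be the pointed simplicial set whose
$p$-simplices, other than the base point, are the flags
$0=V_0\subseteq\cdots\subseteq V_p=V$. The $i$th face omits $V_i$, and is the
base point if the result does not run from $0$ to $V$. By the Solomon--Tits
theorem (see \cite[Chapter 4]{ab}), the reduced integral homology of $S(V)$ is
concentrated in degree $n$. This group is the Steinberg module $\St(V)$. It is
a subgroup of the free abelian group on the complete flags.

A basis $v_1,\ldots,v_n$ determines the apartment class
\[
[v_1,\ldots,v_n]=\sum_{w\in\mathfrak S_n}\mathrm{sgn}(w)\,
\big(\langle v_{w(1)}\rangle\subset\langle v_{w(1)},v_{w(2)}\rangle
\subset\cdots\big)\in\St(V).
\]
It is alternating and depends only on the lines $\langle v_i\rangle$. The
Solomon--Tits theorem also says that the classes of the apartments containing
any one complete flag span $\St(V)$. Shuffling flags defines an associative
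product $\ast:\St(V)\otimes\St(V')\to\St(V\oplus V')$, which concatenates
apartment classes. From the case $n=2$ we obtain the relation
\begin{equation}\label{eq:three}
[v,w,\ldots]=[v,v+w,\ldots]+[v+w,w,\ldots].
\end{equation}

\subsection{Graded algebras and the bar construction}

We work with chain complexes $X=\bigoplus_{n\geq0}X_n$ over $k$ carrying an
additional grading by \emph{rank}, and write $H_{n,d}(X)=H_d(X_n)$. Signs
depend only on the homological degree $d$. Tensor products over algebras are
derived, and $\Sigma$ raises the degree by one. We say that $X$ has
\emph{excess at least $c$} if
\[
H_{n,d}(X)=0\qquad\text{whenever }d<2n+c.
\]
Such lower bounds add under tensor product over $k$.

By an \emph{algebra} we mean an $E_\infty$-algebra $A$ in these complexes with
$A_0=k$. It is augmented, and we let $A_+$ denote its part of positive rank.
Its bar construction $BA=k\otimes_Ak$ is again an algebra. We use the following
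standard facts (see \cite{lurie} and \cite{cells}).
\begin{enumerate}
\item[(a)] The bar filtration of $X\otimes_AY$ has quotients
$X\otimes(\Sigma A_+)^{\otimes s}\otimes Y$, $s\geq0$. It is finite in each
rank.
\item[(b)] Relative tensor products of algebras are pushouts. Hence $B$ is the
suspension functor of augmented algebras, and commutes with pushouts.
\item[(c)] When $k=\Q$, algebras are modelled by strictly commutative
differential graded algebras.
\end{enumerate}

\begin{lem}\label{lem:descent}
Let $A$ be an algebra and let $c\geq0$. If $(BA)_+$ has excess at least $c+1$,
then $A_+$ has excess at least $c$.
\end{lem}

\begin{proof}
Let $n\geq1$ and assume the conclusion in smaller ranks. By (a), $\Sigma A_n$
is a subcomplex of $(BA)_n$. The quotient $Y$ is filtered by tensor products of
two or more complexes $\Sigma A_i$ with $0<i<n$, so it has excess at least
$2(c+1)\geq c+2$. For $d<2n+c$ the outer terms of the exact sequence
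\[
H_{d+2}(Y)\to H_d(A_n)\to H_{d+1}((BA)_n)
\]
are therefore zero.
\end{proof}

\section{The module $\St(V)\otimes\St(V)$}\label{sec:st}

In this section we compute the $\GL(V)$-coinvariants of
$\St^2(V):=\St(V)\otimes\St(V)$. For fields the answer is
\cite[Theorem C]{gkrw}, and the generators used below are those of Charlton,
Radchenko and Rudenko \cite{crr}. We give a proof which does not use
commutativity.

We extend the product $\ast$ to $\St^2$ factor by factor. For a basis
$x_1,\ldots,x_n$ of $V$, the associated \emph{Coxeter pair} is
\[
C(x_1,\ldots,x_n):=[x_1,\ldots,x_n]\otimes
[x_1,\,x_1+x_2,\,\ldots,\,x_1+\cdots+x_n].
\]

\begin{lem}\label{lem:shuffle}
A product of Coxeter pairs is an integral linear combination of Coxeter pairs.
\end{lem}

\begin{proof}
Let $v_1,\ldots,v_a,w_1,\ldots,w_b$ be a basis, and put $v_0=w_0=0$. Then
\[
[v_1,\ldots,v_a,w_1,\ldots,w_b]=\sum\pm
[v_{i_1}+w_{j_1},\ldots,v_{i_{a+b}}+w_{j_{a+b}}],
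\]
where the sum is over the lattice paths
$(0,0),(i_1,j_1),\ldots,(i_{a+b},j_{a+b})=(a,b)$ with steps $(1,0)$ and
$(0,1)$. This is trivial if $ab=0$. Otherwise it follows by applying
\eqref{eq:three} to $v_a,w_b$ and using induction on $a+b$.

Take $v_i=x_1+\cdots+x_i$ and $w_j=y_1+\cdots+y_j$. The vectors attached to a
path are then the partial sums of a shuffle of $(x_i)$ and $(y_j)$. So
$C(x_1,\ldots,x_a)\ast C(y_1,\ldots,y_b)$ is a signed sum of the Coxeter pairs
of the shuffles.
\end{proof}

\begin{lem}\label{lem:adapted}
Let $f:V\to D$ be a nonzero linear form. Then $\St^2(V)$ is spanned by the
elements $C(x_1,\ldots,x_r)\ast u$ where
\[
r\geq1,\qquad f(x_1)=1,\qquad f(x_2)=\cdots=f(x_r)=0,
\]
and $u\in\St^2(U)$ for a complement $U\subseteq\ker f$ of
$\langle x_1,\ldots,x_r\rangle$.
\end{lem}

\begin{proof}
We use induction on $\dim V$, the case of a line being clear. Put $K=\ker f$.
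Using the apartments which contain a flag through $K$, we see that the first
factor $\St(V)$ is spanned by the classes $[y]\ast s$ with $f(y)=1$ and
$s\in\St(K)$. Fix $y$. Using the apartments which contain a flag through
$\langle y\rangle$, we see that the second factor is spanned by the classes
$[y]\ast\gamma(t)$, where $t\in\St(K)$ and
\[
\gamma(x)=x+y\,g(x)
\]
for some linear form $g:K\to D$. Indeed, every complement of
$\langle y\rangle$ has the form $\gamma(K)$.

It is therefore enough to treat $([y]\ast s)\otimes([y]\ast\gamma(t))$. If
$g=0$, this is $C(y)\ast(s\otimes t)$, which has the required form. If
$g\neq0$, note that the expression is additive in $s\otimes t$. By induction,
applied to $(K,g)$, we may replace $s\otimes t$ by $C(x_1,\ldots,x_r)\ast u$,
with $g(x_1)=1$ and with $g$ vanishing on $x_2,\ldots,x_r$ and on $U$. Then
$\gamma$ fixes $U$ pointwise and sends $x_1+\cdots+x_i$ to $y+x_1+\cdots+x_i$.
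So the element becomes $C(y,x_1,\ldots,x_r)\ast u$, as required.
\end{proof}

Declaring the complete flags to be orthonormal defines a $\GL(V)$-invariant
pairing $\langle-,-\rangle:\St^2(V)\to\Z$.

\begin{thm}\label{thm:coinv}
The pairing induces an isomorphism $\St^2(V)_{\GL(V)}\cong\Z$.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:shuffle} and \ref{lem:adapted} and induction on $\dim V$,
the Coxeter pairs span $\St^2(V)$. They form a single orbit, so the
coinvariants are cyclic.

The only line common to the two apartments of $C(x_1,\ldots,x_n)$ is
$\langle x_1\rangle$, and modulo this line they become the apartments of
$C(x_2,\ldots,x_n)$. By induction they share exactly one complete flag, which
has coefficient $1$ in both. So the pairing takes the value $1$ on a Coxeter
pair.
\end{proof}

\section{The algebra $P$}\label{sec:P}

Direct sum of $D$-vector spaces makes
\[
R:=\bigoplus_{n\geq0}C_\bullet(BG_n;k)
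\]
into an algebra. Let $\sigma\in H_{1,0}(R)$ be the class of a point. Sending a
vector space to its dimension gives a map of algebras $R\to N:=k[\sigma]$. We
define
\[
P:=k\otimes_RN.
\]
The purpose of this section is to show that $P_+$ has excess at least $0$.

\begin{lem}\label{lem:b2}
There are isomorphisms
\[
H_{n,d}(B^2R)\cong H_{d-2n}(G_n;\St^2(D^n)\otimes k).
\]
The homology of $B^2N$ is one-dimensional in each bidegree $(n,2n)$ and zero
otherwise. The map $B^2R\to B^2N$ is an isomorphism on $H_{n,2n}$.
\end{lem}

\begin{proof}
Let $V=D^n$. The complex $B^2R$ is the realization of the bisimplicial object
$(p,q)\mapsto R^{\otimes pq}$. In rank $n$, it is the complex of reduced
$G_n$-equivariant chains on the following pointed bisimplicial set
$\tilde S(V)$, the two-fold splitting complex of \cite[\S17]{cells}. Its
$(p,q)$-simplices, other than the base point, are the decompositions
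\[
V=\bigoplus_{1\leq i\leq p,\ 1\leq j\leq q}V_{ij}.
\]
Inner faces add two adjacent rows or columns. An outer face deletes the first
or last row or column if it is zero, and is the base point otherwise.

Taking partial sums of rows and of columns defines an equivariant map of
bisimplicial sets $\tilde S(V)\to S(V)\wedge S(V)$. Any two flags have a common
adapted basis, so this map is surjective. On both sides the orbits of
$(p,q)$-simplices are classified by the array $(\dim V_{ij})$, which can be
recovered from the dimensions of the intersections of the two flags. The
stabilizer of a decomposition is $\prod\GL(V_{ij})$. The stabilizer of its
image is the group $\Gamma_I$ of Lemma \ref{lem:triangular}, where $I$ is the
set of pairs $(i,j)$ with the product order. By that lemma and Shapiro's lemma,
the map is an isomorphism on equivariant homology in each bidegree, and hence
after realization. The reduced homology of $S(V)\wedge S(V)$ is $\St^2(V)$ in
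degree $2n$. This proves the first statement.

The homology of $(BN)_+$ is a single copy of $k$ in bidegree $(1,1)$. So the
second statement follows from the bar filtration.

Finally, $(B^2N)_n$ is the reduced chain complex of the bisimplicial set of
arrays of dimensions. The map from $(B^2R)_n$ is given by passing to orbits, and
it factors through the equivariant chains on $S(V)\wedge S(V)$. A nondegenerate
array has no zero row or column. Thus the normalized chains vanish above total
degree $2n$, and in that degree they have the permutation matrices as a basis.
Two complete flags have the identity matrix as their array exactly when they
are equal. So the coefficient of the identity matrix in the image of
$s\otimes t\in\St^2(V)$ is $\langle s,t\rangle$. The third statement now
follows from Theorem \ref{thm:coinv}.
\end{proof}

\begin{thm}\label{thm:excess}
$H_{n,d}(P)=0$ for $d<2n$.
\end{thm}

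\begin{proof}
Let $C$ be the cone of the map of $B^2R$-modules $B^2R\to B^2N$. By Lemma
\ref{lem:b2}, $B^2R$ has excess at least $0$ and $C$ has excess at least $2$.
The bar filtration shows that $k\otimes_{B^2R}C$ has excess at least $2$. Since
$B$ commutes with pushouts, this complex is the cone of the unit map
\[
k\to k\otimes_{B^2R}B^2N\simeq B^2P.
\]
So $(B^2P)_+$ has excess at least $2$. Apply Lemma \ref{lem:descent}, first
with $A=BP$, $c=1$, and then with $A=P$, $c=0$.
\end{proof}

\section{The stability theorems}

Let $M$ be the cone of left multiplication by $\sigma$ on $R$. It is a right
$R$-module with $M_0=k$, and
\[
H_{n,d}(M)=H_d(G_n,G_{n-1};k)\qquad(n\geq1).
\]

\begin{lem}\label{lem:filtration}
For $n\geq1$, the complex $\Sigma M_n$ is equivalent to a complex with a finite
filtration whose successive quotients, starting from the bottom, are
\[
M_{n-1}\otimes P_1,\quad M_{n-2}\otimes P_2,\quad\ldots,\quad M_0\otimes P_n.
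\]
\end{lem}

\begin{proof}
The complex $M\otimes_RN$ is the cone of multiplication by $\sigma$ on
$k[\sigma]$, so it is acyclic in rank $n$. Filter $M$ by the submodules
$\bigoplus_{j\geq i}M_j$. The algebra $R$ acts on each quotient $M_i$ through
the augmentation, so that $M_i\otimes_RN\simeq M_i\otimes P$. Thus
$(M\otimes_RN)_n$ is filtered with quotients $M_i\otimes P_{n-i}$,
$0\leq i\leq n$. The bottom term is $M_n$, and the quotient of an acyclic
complex by $M_n$ is equivalent to $\Sigma M_n$.
\end{proof}

\begin{cor}\label{cor:slope}
Let $\mu>0$. Suppose that $H_{j,b}(P)=0$ whenever $j\geq1$ and $b-1<\mu j$.
Then $H_{n,d}(M)=0$ for $d<\mu n$.
\end{cor}

\begin{proof}
This is clear for $n=0$. Suppose that $n\geq1$ and $H_{n,d}(M)\neq0$. By Lemma
\ref{lem:filtration} there are $i<n$ and $a+b=d+1$ for which $H_{i,a}(M)$ and
$H_{n-i,b}(P)$ are both nonzero. By induction,
$d=a+(b-1)\geq\mu i+\mu(n-i)$.
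\end{proof}

The next theorem is the analogue for division rings of the results modulo
$\ell$ in \cite[\S1.3]{gkrw}.

\begin{thm}\label{thm:finite}
Suppose that $H_1(D^\times;k)=0$.
\begin{enumerate}
\item $H_d(G_n,G_{n-1};k)=0$ for $2d<3n$.
\item If also $H_3(G_2,G_1;k)=0$, then $H_d(G_n,G_{n-1};k)=0$ for $3d<5n$.
\end{enumerate}
\end{thm}

\begin{proof}
The homology of $M_1$ is the reduced homology of $D^\times$, so it lies in
degrees at least $2$. By Lemma \ref{lem:filtration}, $P_1\simeq\Sigma M_1$.
Hence $H_{1,b}(P)\neq0$ implies $b-1\geq2$. For $j\geq2$, Theorem
\ref{thm:excess} shows that $H_{j,b}(P)\neq0$ implies $b-1\geq2j-1$. Since
$2j-1\geq3j/2$ for $j\geq2$, Corollary \ref{cor:slope} gives (1).

We also have $2j-1\geq5j/3$ for $j\geq3$. So for (2) it remains only to show
that $H_{2,4}(P)=0$. Lemma \ref{lem:filtration} gives an exact sequence
\[
H_3(M_2)\to H_4(P_2)\to H_3(M_1\otimes P_1).
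\]
The first term vanishes by hypothesis. The last vanishes because the homology
of $M_1\otimes P_1$ lies in degrees at least $5$.
\end{proof}

With rational coefficients, the hypothesis on $H_1$ fails for the algebras
that interest us. To do without it we need the following computation.

Let $V$ be a $\Q$-vector space placed in bidegree $(1,1)$, and let $W$ be a
copy of $\bigwedge^2V$ placed in bidegree $(2,3)$. Let $A(V)$ be the free
graded commutative algebra on $V\oplus W$, with the differential which is zero
on $V$ and maps $W$ identically onto $\bigwedge^2V$.

\begin{lem}\label{lem:nilpotent}
If $H_{n,d}(A(V))\neq0$, then $2d\geq3n-\sqrt n$.
\end{lem}

\begin{proof}
Passing to direct limits, we may assume that $V$ is finite-dimensional. Then
$A(V)$, graded by word length, is the Chevalley--Eilenberg cochain complex of
the free two-step nilpotent Lie algebra on $V^*$. By the theorem of
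J\'ozefiak--Weyman \cite{jw} and Sigg \cite{sigg}, its cohomology in word
length $s$ is the sum of the Schur modules $S_\lambda(V)$, where $\lambda$ runs
over the self-conjugate partitions with
\[
2s=|\lambda|+r(\lambda).
\]
Here $r(\lambda)$ is the number of diagonal boxes of $\lambda$, so that
$r(\lambda)^2\leq|\lambda|$.

A word with $a$ letters from $V$ and $b$ letters from $W$ has length $s=a+b$,
rank $n=a+2b$ and degree $d=a+3b=2n-s$. Its rank is its polynomial degree in
$V$. So $S_\lambda(V)$ occurs with $n=|\lambda|$ and $2d=3n-r(\lambda)$.
\end{proof}

\begin{thm}\label{thm:rational}
If $K^M_2(D)\otimes\Q=0$, then $H_d(G_n,G_{n-1};\Q)=0$ for $2d<3n-\sqrt n$.
\end{thm}

\begin{proof}
Take $k=\Q$. Then $N$ is the free algebra on $\sigma$, so there is a map of
algebras $N\to R$ whose composite with $R\to N$ is an equivalence. Put
$\bar R=\Q\otimes_NR$. As a complex, $\bar R$ is equivalent to $M$. Moreover
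\[
P\simeq\Q\otimes_{\bar R}(\bar R\otimes_RN)
\simeq\Q\otimes_{\bar R}(\Q\otimes_NN)\simeq B\bar R.
\]

By induction on the rank, $\bar R$ has a minimal model $(\Lambda X,\partial)$.
Here $\Lambda X$ is the free graded commutative algebra on a bigraded vector
space $X$ of positive rank, and $\partial X$ consists of decomposable elements.
The bar construction of a minimal algebra $\Lambda X$ has homology
$\Lambda(\Sigma X)$. So Theorem \ref{thm:excess} gives
\[
X_{n,d}=0\qquad\text{for }d<2n-1.
\]
Put $V=X_{1,1}=D^\times_{\ab}\otimes\Q$. All the other generators lie in
bidegrees $(n,d)$ with $2d\geq3n$. Generators of rank one are cycles, and
therefore
\[
H_2(G_2,G_1;\Q)=H_{2,2}(\Lambda X)={\textstyle\bigwedge^2}V/\partial X_{2,3}.
\]

Let $a\in D\setminus\{0,1\}$. The product of the classes of $a$ and $1-a$ in
this group comes from $H_2(\GL_2(E),\GL_1(E);\Q)$, where $E=F(a)$ is an infinite
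commutative subfield of $D$. It is therefore zero by Theorem \ref{thm:suslin}.
Thus the product $V\otimes V\to H_{2,2}(\Lambda X)$ factors through
$K_2^M(D)\otimes\Q=0$. It follows that $\partial X_{2,3}=\bigwedge^2V$.

Choose $W\subseteq X_{2,3}$ mapping isomorphically onto $\bigwedge^2V$, and
write $X=V\oplus W\oplus X'$. The subalgebra generated by $V\oplus W$ is
$A(V)$, and $\Lambda X=A(V)\otimes\Lambda X'$. The ideals
$\bigoplus_{j\geq i}A(V)_j\otimes\Lambda X'$ are subcomplexes, and they form a
filtration which is finite in each rank. Its quotients are the tensor products
of complexes $A(V)_i\otimes\Lambda X'$, where $\Lambda X'$ carries the
differential of $\Q\otimes_{A(V)}\Lambda X$.

Every element of $\Lambda X'$ of rank $n-i$ has degree at least $3(n-i)/2$. By
Lemma \ref{lem:nilpotent}, if $H_{n,d}(\Lambda X)\neq0$ then for some
$0\leq i\leq n$ we have
\[
2d\geq(3i-\sqrt i)+3(n-i)\geq3n-\sqrt n.\qedhere
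\]
\end{proof}

\section{Division algebras over local fields}

In this section $F$ is a local field of any characteristic, and $D$ is a
central division algebra of degree $m$ over $F$.

\begin{lem}\label{lem:symbols}
If $m\geq2$, then $K_2^M(D)\otimes\Q=0$.
\end{lem}

\begin{proof}
For $a\in D^\times$ the elements $\Nrd(a)$ and $a^m$ have the same class in
$D^\times_{\ab}$, by Wedderburn's factorization theorem (see \cite{draxl}).
Also $\Nrd(a)=a^m$ for $a\in F^\times$. So the reduced norm identifies
$D^\times_{\ab}\otimes\Q$ with $F^\times\otimes\Q$. Let $\beta$ be a
bimultiplicative map from $F^\times\times F^\times$ to a $\Q$-vector space,
such that
\[
\beta(\Nrd(a),\Nrd(1-a))=0\qquad\text{for all }a\in D\setminus\{0,1\}.
\]
We must show that $\beta=0$.

Choose $a\in D$ generating a separable extension of $F$ of degree $m$. If $F$ is
nonarchimedean, we multiply $a$ by an element of $F$ to arrange that $|a|>1$.
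Put $x=\Nrd(a)$ and $y=\Nrd(1-a)$. The minimal polynomial $f(T)$ of $a$
satisfies $f(0)=(-1)^mx$ and $f(1)=y$.

For $u,v\in F$ consider the polynomial $f(T)+uT+v$. It is monic of degree $m$
because $m\geq2$. For small $u$ and $v$ it is irreducible and has a root in
$F(a)$. This follows from Krasner's lemma in the nonarchimedean case, and from
the sign of the discriminant when $F=\R$. It is then the reduced characteristic
polynomial of an element of $D$. Its values at $0$ and $1$ are $f(0)+v$ and
$f(1)+u+v$, and these fill a neighbourhood of $(f(0),f(1))$. Hence there is a
neighbourhood $U$ of $1$ in $F^\times$ with $\beta(xs,yt)=0$ for all
$s,t\in U$. Expanding, we obtain
\[
\beta(x,y)=\beta(x,t)=\beta(s,y)=\beta(s,t)=0\qquad(s,t\in U).
\]

If $F=\R$, then $U$ generates a subgroup of finite index in $F^\times$, and we
are done. If $F$ is nonarchimedean, then $U$ generates a group containing a
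subgroup of finite index in the units. Moreover $x$ and $y$ have nonzero
valuation. So each of the sets $U\cup\{x\}$ and $U\cup\{y\}$ spans
$F^\times\otimes\Q$, and again $\beta=0$.
\end{proof}

Together with Theorem \ref{thm:rational} this gives:

\begin{cor}\label{cor:local}
If $m\geq2$, then $H_d(G_n,G_{n-1};\Q)=0$ for $2d<3n-\sqrt n$.
\end{cor}

We now take $D=\HH$, so that $\HH^\times=\R_{>0}\times\mathrm{SU}(2)$. We use
two known results.
\begin{enumerate}
\item[(i)] The discrete group $\mathrm{SU}(2)$ is perfect, and the inclusion of
a maximal torus induces a surjection
$\bigwedge^2(\R/\Z)\to H_2(\mathrm{SU}(2);\Z)$. The second statement is due to
Mather; see \cite{ad} and \cite{sah}.
\item[(ii)] The natural map
$H_\bullet(\GL(\HH);\Z/\ell)\to H_\bullet(B\mathrm{Sp};\Z/\ell)$ is an
isomorphism, where $\GL(\HH)=\bigcup_nG_n$ and $B\mathrm{Sp}$ is the
topological classifying space. This is due to Suslin \cite{sus:loc}; see also
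\cite[VI.3]{weibel}.
\end{enumerate}

\begin{thm}\label{thm:quat}
For $D=\HH$ and every prime $\ell$, $H_d(G_n,G_{n-1};\Z/\ell)=0$ for $3d<5n$.
\end{thm}

\begin{proof}
Take $k=\Z/\ell$. The group $\R_{>0}$ is uniquely divisible, so it has the
$k$-homology of a point. By (i), $H_2(\mathrm{SU}(2);\Z)$ is divisible and
$H_1(\mathrm{SU}(2);\Z)=0$. Hence $H_1(G_1;k)=H_2(G_1;k)=0$.

Theorem \ref{thm:finite} (1) now shows that $H_4(G_n,G_{n-1};k)=0$ for all
$n\geq3$. So $H_3(G_2;k)$ injects into $H_3(\GL(\HH);k)$, which is zero by
(ii). The exact sequence
\[
H_3(G_2;k)\to H_3(G_2,G_1;k)\to H_2(G_1;k)
\]
gives $H_3(G_2,G_1;k)=0$, and Theorem \ref{thm:finite} (2) applies.
\end{proof}

\begin{cor}\label{cor:integral}
For $D=\HH$, $H_d(G_n,G_{n-1};\Z)=0$ for $2d<3n-\sqrt n$.
\end{cor}

\begin{proof}
For $n=1$ only $d=0$ is in question. For $n\geq2$ we have $n+3\sqrt n\geq6$,
and so
\[
3(d+1)<\tfrac32(3n-\sqrt n)+3\leq5n.
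\]
Thus $H_{d+1}(G_n,G_{n-1};\Z/\ell)=0$ for every $\ell$ by Theorem
\ref{thm:quat}, and $H_d(G_n,G_{n-1};\Z)$ is torsion-free. It is a torsion group
by Corollary \ref{cor:local}.
\end{proof}

\begin{cor}\label{cor:milnor}
Let $G$ be the Lie group $\GL_n(\HH)$ or $\SL_n(\HH)$. For every prime $\ell$
and all $d\leq(5n+1)/3$, the map
\[
H_d(BG^\delta;\Z/\ell)\to H_d(BG;\Z/\ell)
\]
is an isomorphism.
\end{cor}

\begin{proof}
Since $\GL_n(\HH)=\R_{>0}\times\SL_n(\HH)$, it is enough to treat
$\GL_n(\HH)$. The hypothesis says that $3(d+1)<5(n+1)$. So Theorem
\ref{thm:quat} shows that $H_d(G_n;\Z/\ell)\to H_d(\GL(\HH);\Z/\ell)$ is an
isomorphism. On the topological side, $BG\simeq B\mathrm{Sp}(n)$ has the
homology of $B\mathrm{Sp}$ in degrees up to $4n+3$. The result follows from
(ii).
\end{proof}

We end with the upper bound on the slope. It includes the commutative case
$m=1$.

\begin{lem}\label{lem:upper}
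For all $m,n\geq1$, $H_{mn}(G_n,G_{n-1};\Q)\neq0$.
\end{lem}

\begin{proof}
Let $E$ be a splitting field of $D$. The embedding $G_n\to\GL_{mn}(E)$ and
Theorem \ref{thm:suslin} give a homomorphism
\[
\psi:H_{mn}(G_n;\Z)\to K^M_{mn}(E)
\]
which kills the image of $H_{mn}(G_{n-1};\Z)$. It suffices to show that the
image of $\psi$ is not a torsion group.

For $a_1,\ldots,a_m\in F^\times$, consider the class
$a_1\wedge\cdots\wedge a_m\in H_m(F^\times;\Z)$. The centre $F^\times$ of $G_1$
maps diagonally to $(E^\times)^m\subset\GL_m(E)$. So the image of this class is
the Pontryagin product
\[
\prod_{i=1}^m\big(a_i^{(1)}+\cdots+a_i^{(m)}\big),
\]
where $a^{(j)}$ is the class of $a$ in the $j$th factor. A term of the
expansion which omits some factor comes from a conjugate of $\GL_{m-1}(E)$. Each
of the remaining $m!$ terms maps to $\{a_1,\ldots,a_m\}$, since both the
Pontryagin product and the product in $K^M_\bullet(E)$ are anticommutative.
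Taking the block product of $n$ such classes, we see that the image of $\psi$
contains $(m!)^n\{a_1,\ldots,a_{mn}\}$ for all $a_i\in F^\times$.

A local field is uncountable, so we may take the $a_i$ to be algebraically
independent over the prime field. There is then a valuation
$\nu:E^\times\to\Gamma$ for which the $\nu(a_i)$ are linearly independent: extend
a monomial valuation of the field which they generate. For every $a\neq0,1$,
either one of $\nu(a)$ and $\nu(1-a)$ is zero or the two are equal. So $\nu$
induces a homomorphism $K^M_{mn}(E)\to\bigwedge^{mn}(\Gamma\otimes\Q)$, and this
is nonzero on $\{a_1,\ldots,a_{mn}\}$.
\end{proof}

\end{document}
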